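\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{rem}[equation]{Remark}
\newtheoremstyle{para}{}{}{}{}{\bfseries}{.}{.5em}{\thmnumber{#2}.\thmnote{ #3}}
\theoremstyle{para}
\newtheorem{pp}[equation]{}
\setlist[enumerate]{label={\upshape(\alph*)}}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cO}{\mathcal{O}}
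\newcommand{\sB}{\mathscr{B}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\lp}{(\!(}
\newcommand{\rp}{)\!)}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Loop torsors and Serre's question on zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre asked whether a torsor under a connected linear algebraic group has a rational point as soon as it has a zero-cycle of degree one. For a reductive group over a field $k$, of any type and in any characteristic, we prove that a positive answer over $k$ implies a positive answer over $k(t_1,\dots,t_n)$. In particular, the answer is positive for the split group of type $E_8$ over $\bC(t_1,\dots,t_n)$ and over $\bQ(t_1,\dots,t_n)$. We deduce this from a local theorem: a torsor over a discretely valued field that is unramified over finite extensions of coprime degrees is itself unramified. The proof replaces corestriction by a norm principle on weighted projective lines, which also extends the Bayer-Fluckiger--Lenstra theorem to all reductive groups.
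\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Serre's question on zero-cycles}
A class in abelian Galois cohomology that dies over finite extensions of coprime degrees is zero, by corestriction. Serre asked in \cite[\S2.4]{Ser95} whether this persists for torsors under connected linear algebraic groups. In geometric terms, the question is whether a torsor with a zero-cycle of degree one has a rational point. The analogue for general homogeneous spaces is false by \cite{Flo04} and \cite{Par05}.

The positive results in the literature restrict either the group or the field. On the side of the group, they begin with the theorems of Springer \cite{Spr52} and Bayer-Fluckiger--Lenstra \cite{BL90} on forms in extensions of odd degree. Away from characteristic $2$, they cover many classical groups and the quasi-split groups without factors of type $E_8$, see \cite{Bla11} and \cite{Bha16}. The arguments go type by type, and $E_8$ escapes them; see \cite{Tot04} for its splitting fields. On the side of the field, Sansuc \cite{San81} treated number fields. Recently, Ofek--Reichstein--Scavia \cite{ORS26} treated, even for zero-cycles of any degree, constant groups over iterated Laurent series fields such as $\bC\lp t_1\rp\cdots\lp t_n\rp$.

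Our main goal is Theorem \ref{thm:rational}: for every field $k$ and every reductive $k$-group $G$,
\begin{equation}\label{eq:main}
\begin{gathered}
\text{a $G$-torsor over $k(t_1,\dots,t_n)$ with a zero-cycle of degree one}\\
\text{descends to a $G$-torsor over $k$ with a zero-cycle of degree one.}
\end{gathered}
\end{equation}
Thus, Serre's question has a positive answer for $G$ over $k(t_1,\dots,t_n)$ whenever $k$ is algebraically closed, finite, real closed, or a number field. For instance, a group of type $E_8$ over $\bC(t_1,\dots,t_n)$ that splits over extensions of coprime degrees is split. For $n\le 2$ every such group is split by \cite{dJHS11}; for $n\ge 3$ we know of no earlier proof. The same conclusions hold over function fields of retract rational varieties (Theorem \ref{thm:retract}). For split groups, we also obtain a positive answer over function fields of curves over higher local fields (Theorem \ref{thm:semiglobal}).

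\subsection{Torsors over loop fields}
Bouthier--\v{C}esnavi\v{c}ius control torsors under tame tori over $R\lp t\rp$ by means of the trace map: a class that dies over $R\lp t^{1/d}\rp$ is killed by $d$, see the proof of \cite[Theorem 3.2.4]{BC22}. The statement \eqref{eq:main} rests on a substitute for this argument that applies to reductive groups when $R$ is a field, and equally in mixed characteristic. Let $\cO$ be a complete discrete valuation ring with fraction field $F$, let $G$ be a reductive $\cO$-group, and call a $G$-torsor over $F$ \emph{unramified} if it extends to $\cO$. By Theorem \ref{thm:local},
\begin{equation}\label{eq:local}
\begin{gathered}
\text{a $G$-torsor over $F$ that is unramified over finite extensions}\\
\text{of coprime degrees is unramified over $F$.}
\end{gathered}
\end{equation}
There is no assumption on the residue field, and the extensions may be wild or inseparable. More generally, if the degrees have greatest common divisor $n$ and the torsor is tame, then every extension whose ramification index is divisible by $n^2$ kills its ramification.

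\subsection{A norm principle for Kummer torsors}
A tame torsor over $F$ is the value $\sP(\pi)$, at a uniformizer $\pi$, of a $G$-torsor $\sP$ over the classifying stack $\B\mu_m$ (Theorem \ref{thm:tame}). It is unramified if and only if the homomorphism from $\mu_m$ that defines $\sP$ extends to a cocharacter over the residue field $k$ (Proposition \ref{prop:criterion}). Descriptions of this kind belong to Bruhat--Tits theory and to the theory of loop torsors, see \cite{BS15} and \cite{CGP17}. We include proofs because we need $m$ to be allowed to be divisible by the residue characteristic.

The new step is Proposition \ref{prop:norm}. Suppose that $\sP(cs^n)$ is unramified at $s=0$ over a simple extension $k[s]/(q)$ of degree $d$. Then $\sP(c\,q(s)^n)$ extends to the affine line, and hence to a weighted projective line, where every torsor comes from $\B\bG_m$. Looking at infinity, we find that $\sP(cs^{nd})$ is unramified over $k$. The exponents that work for all $c$ form a subgroup of $\bZ$, and this group takes the place of the missing group law on $H^1(F,G)$. The use of a rational curve to take a norm is in the spirit of Gille's norm principle \cite{Gil97}.

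The same argument gives Corollary \ref{cor:cocharacter}: for a reductive group $H$ over any field,
\begin{equation}\label{eq:cochar}
\begin{gathered}
\text{a homomorphism $\mu_m\to H$ extends to a cocharacter}\\
\text{as soon as it does so over an extension of degree prime to $m$.}
\end{gathered}
\end{equation}
For the element $-1$ of an isometry group, this is the Bayer-Fluckiger--Lenstra theorem.

\subsection{The limits of the method}
We do not answer Serre's question over an arbitrary field, not even for the split group of type $E_8$. In \eqref{eq:main} the group must be defined over $k$, and in \eqref{eq:local} it must be reductive over $\cO$. In particular, we do not compare two nonconstant torsors that become isomorphic over extensions of coprime degrees. For a general field, what we obtain is that any failure of the question is birational in nature: it forces an explicit homogeneous space not to be retract rational (Corollary \ref{cor:birational}).

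\subsection{Notation and conventions}\label{conv}
Reductive group schemes have connected fibers, and torsors are right torsors for the fppf topology. A $G$-torsor over a quotient stack $[Y/D]$ is a $D$-equivariant $G$-torsor over $Y$. Finite field extensions \emph{have coprime degrees} if the greatest common divisor of their degrees is $1$. A torsor over a field $F$ has a zero-cycle of degree one if and only if it becomes trivial over finitely many extensions of coprime degrees. This property is preserved by every field extension $F'/F$: for a finite $F_i/F$, the degree $[F_i:F]$ is an integral linear combination of the degrees over $F'$ of the residue fields of $F_i\otimes_FF'$. We say that \emph{Serre's question has a positive answer for $G$ over $F$} if every $G_F$-torsor with a zero-cycle of degree one is trivial.

For a discrete valuation ring $\cO$ with fraction field $F$ and a reductive $\cO$-group $G$, a $G$-torsor over $F$ is \emph{unramified} if it is the generic fiber of a $G$-torsor over $\cO$. By Beauville--Laszlo glueing \cite[Lemma 2.2.11 (b)]{BC22}, this may be tested over the completion. Consequently, a torsor over a dense open of a Dedekind scheme extends to the whole scheme if it is unramified over the completion at each missing point. When $\cO$ is complete, a finite extension $F'/F$ has degree $ef$, where $e$ is its ramification index and $f$ is its residue degree. It is \emph{tame} if its residue field extension is separable and $e$ is invertible in $\cO$.

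\section{Torsors over root stacks}

In this chapter we express the ramification of a tame torsor in terms of a homomorphism from $\mu_m$. The geometric tools are gathered in \S\ref{sec:rigidity}. We use them in \S\ref{sec:kummer} to describe tame torsors and to recognize the unramified ones.

\subsection{Rigidity and extension of equivariant torsors}\label{sec:rigidity}
The goals of this section are Propositions \ref{prop:weighted} and \ref{prop:compare}. Both are variants of known results, and both follow by extending a torsor across the fixed point of a surface with a $\bG_m$-action. For earlier uses of this method and of these statements, see \cite{MT16} and \cite{AHH21}.

\begin{pp}[Torsors over classifying stacks]\label{pp:classifying}
Let $A$ be a ring, let $G$ be a smooth affine $A$-group, and let $D$ be either $\mu_m$ or $\bG_m$. A $G$-torsor over $(\B D)_A$ amounts to a $G$-torsor $P$ over $A$, its \emph{underlying torsor}, together with a homomorphism $D\to\Aut_G(P)$.

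If $A$ is Henselian local with residue field $k$, then every $G$-torsor over $(\B D)_k$ lifts to $(\B D)_A$. Indeed, $P$ lifts because $H^1(A,G)\to H^1(k,G)$ is bijective \cite[Theorem 2.1.6]{BC22}. The homomorphism lifts because the functor of homomorphisms from $D$ to a smooth affine group is a smooth scheme \cite[Expos\'e XI, Corollaire 4.2]{SGA3}.
\end{pp}

\begin{lem}\label{lem:rigid}
Let $A$, $G$, $D$ be as in \S\ref{pp:classifying}, let $D$ act on an affine $A$-scheme $\Spec(B)$, and let $J\subset B$ be a homogeneous ideal such that
\[
\textstyle B_\chi\xrightarrow{\ \sim\ }\varprojlim_n\,(B/J^n)_\chi\quad\text{for every character $\chi$ of $D$.}
\]
Two $G$-torsors over $[\Spec(B)/D]$ that are isomorphic over $[\Spec(B/J)/D]$ are isomorphic.
\end{lem}

\begin{proof}
The functor of isomorphisms between the two torsors is a smooth affine $B$-scheme $\Spec(C)$ with a $D$-action. We are given a graded $B$-algebra map $C\to B/J$, and we seek one to $B$.

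Let $\sigma\colon C\to B/J^n$ be a graded $B$-algebra map. By smoothness, it lifts to a $B$-algebra map $\sigma'\colon C\to B/J^{n+1}$. For a homogeneous $c\in C$, let $\sigma''(c)$ be the component of $\sigma'(c)$ of the same degree as $c$. The other components lie in the square-zero ideal $J^n/J^{n+1}$, so $\sigma''$ is multiplicative. Thus, $\sigma''$ is a graded $B$-algebra map that lifts $\sigma$. It remains to pass to the limit in each degree.
\end{proof}

\begin{eg}\label{eg:cone}
Let $\bG_m$ act linearly on $\bA^r_K$, for a field $K$, with weights that are all positive or all negative. Lemma \ref{lem:rigid} applies to the ideal of the origin. Therefore, every $G$-torsor over $[\bA^r_K/\bG_m]$ is the pullback of its restriction to the origin $(\B\bG_m)_K$.
\end{eg}

\begin{lem}\label{lem:purity}
Let $A$ be a ring, let $G$ be a reductive $A$-group, and let $Y$ be a regular $A$-scheme of dimension $2$ with a $\bG_m$-action. Let $U\subset Y$ be the complement of a $\bG_m$-stable closed point of codimension $2$. Every $G$-torsor over $[U/\bG_m]$ extends to $[Y/\bG_m]$.
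\end{lem}

\begin{proof}
By \cite[Th\'eor\`eme 6.13]{CTS79}, a torsor under a reductive group over the punctured spectrum of a regular local ring of dimension $2$ extends over the closed point. Hence the underlying torsor over $U$ extends to $Y$. The equivariant structure is a section over $\bG_m\times U$ of an affine $(\bG_m\times Y)$-scheme of isomorphisms. It extends to $\bG_m\times Y$ because this scheme is normal and the complement has codimension $2$. The cocycle condition holds by density.
\end{proof}

\begin{pp}[The weighted projective line]\label{pp:weighted}
For a field $K$ and an $m\ge1$, we set
\[
\bP(1,m)_K=[(\Spec(K[u,v])\setminus\{0\})/\bG_m],\quad\text{where $u$ has weight $1$ and $v$ has weight $m$.}
\]
The open $\{u\neq0\}$ is the affine line with coordinate $s=v/u^m$. The open $\{v\ne0\}$ is $[\Spec(K[u])/\mu_m]$, and on the overlap we have $u^m=1/s$. The \emph{point at infinity} $\{u=0\}$ is $(\B\mu_m)_K$, and it maps to $(\B\bG_m)_K$ by the inclusion $\mu_m\subset\bG_m$. For $m=1$, we recover $\bP^1_K$.
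\end{pp}

\begin{prop}\label{prop:weighted}
For a reductive group $G$ over a field $K$, every $G$-torsor over $\bP(1,m)_K$ is the pullback of a $G$-torsor over $(\B\bG_m)_K$. In particular, its restriction to the affine line $\{u\ne0\}$ descends to $K$.
\end{prop}

\begin{proof}
We extend the torsor to $[\bA^2_K/\bG_m]$ by Lemma \ref{lem:purity} and apply Example \ref{eg:cone}. The map $\{u\neq0\}\to\B\bG_m$ classifies a trivial line bundle, so it factors through $\Spec(K)$.
\end{proof}

\begin{pp}[The root stack of a discrete valuation ring]\label{pp:root}
Let $\cO$ be a discrete valuation ring with uniformizer $\pi$, fraction field $F$, and residue field $k$. For an $m\geq1$, we set
\[
\sX_m=[\Spec(\cO[\varpi]/(\varpi^m-\pi))/\mu_m],\quad\text{where $\varpi$ has weight $1$.}
\]
The closed substack $\{\varpi=0\}$ is the \emph{residual gerbe} $(\B\mu_m)_k$, and its complement is $\Spec(F)$. The canonical map $\sX_m\to(\B\mu_m)_\cO$ is the identity on the residual gerbe. Over $\Spec(F)$, it classifies the torsor of $m$-th roots of $\pi$.
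\end{pp}

\begin{prop}\label{prop:compare}
In the setting of \S\ref{pp:root}, let $G$ be a reductive $\cO$-group. Let $\sP$ be a $G$-torsor over $\sX_m$ and let $P$ be a $G$-torsor over $\cO$ such that $\sP_F\simeq P_F$. There is a $G$-torsor $\sQ$ over $(\B\bG_m)_k$ whose underlying torsor is $P_k$ and whose restriction to $(\B\mu_m)_k$ is the restriction of $\sP$ to the residual gerbe. In particular, two $G$-torsors over $\cO$ with isomorphic generic fibers have isomorphic special fibers.
\end{prop}

\begin{proof}
We consider the surface
\[
Y=\Spec(\cO[x,y]/(x^my-\pi)),\quad\text{where $x$ has weight $1$ and $y$ has weight $-m$.}
\]
It is regular of dimension $2$, and the maximal ideal at its origin is $(x,y)$. The slices $\{y=1\}$ and $\{x=1\}$ give identifications
\[
[\{y\ne0\}/\bG_m]\cong\sX_m\quad\text{and}\quad[\{x\ne0\}/\bG_m]\cong\Spec(\cO),
\]
and these two opens meet in $\Spec(F)$. Thus, $\sP$ and $P$ glue to a torsor over the complement of the origin. By Lemma \ref{lem:purity}, this torsor extends to $[Y/\bG_m]$, and we let $\sQ$ be its restriction to the origin.

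The axes $\{x=0\}$ and $\{y=0\}$ are affine lines over $k$. By Example \ref{eg:cone}, on each of them our torsor is the pullback of $\sQ$. The open orbit of the first axis is the residual gerbe of $\sX_m$, and that of the second is the closed point of $\Spec(\cO)$. This gives the first assertion. The second is its case $m=1$.
\end{proof}

\subsection{Kummer torsors over discretely valued fields}\label{sec:kummer}
Our next aim is to attach a torsor over $\B\mu_m$ to each tame torsor, in Theorem \ref{thm:tame}, and to read off the ramification from it, in Proposition \ref{prop:criterion}.

\begin{pp}[Kummer torsors]\label{pp:kummer}
Let $G$ be a reductive group over a ring $A$ and let $\sP$ be a $G$-torsor over $(\B\mu_m)_A$. For a unit $f$ on an $A$-scheme $S$, we let $[f]$ be the $\mu_m$-torsor of $m$-th roots of $f$, and we let
\[
\sP(f)\quad\text{be the pullback of $\sP$ along}\quad[f]\colon S\to\B\mu_m.
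\]
We write the product of $\mu_m$-torsors multiplicatively, so that $[fg]\cong[f]\cdot[g]$. For $c\in A^\times$ and $n\in\bZ$, we let $\sP_{c,n}$ be the pullback of $\sP$ along the endomorphism $\sT\mapsto[c]\cdot\sT^n$ of $(\B\mu_m)_A$. Then
\[
\sP_{c,n}(f)\simeq\sP(cf^n).
\]
We say that $\sP$ is \emph{liftable} if it is isomorphic to the restriction of a $G$-torsor over $(\B\bG_m)_A$. Equivalently, its homomorphism $\mu_m\to\Aut_G(P)$ extends to $\bG_m$. The $\bG_m$-torsor induced by $[f]$ is trivial, so
\begin{equation}\label{eq:constant}
\sP(f)\simeq\sP(1)_S\quad\text{for every $f$ whenever $\sP$ is liftable.}
\end{equation}
\end{pp}

\begin{prop}\label{prop:criterion}
In the setting of \S\ref{pp:root}, assume that $\cO$ is complete and let $G$ be a reductive $\cO$-group.
\begin{enumerate}
\item\label{crit-a} Every $G$-torsor over $\sX_m$ is the pullback of a $G$-torsor $\sP$ over $(\B\mu_m)_\cO$, so that its generic fiber is $\sP(\pi)$.
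\item\label{crit-b} For a $G$-torsor $\sP$ over $(\B\mu_m)_\cO$, an $a\in\cO^\times$ with image $\bar a\in k$, and an $n\in\bZ$,
\[
\sP(a\pi^n)\ \text{ is unramified}\quad\text{if and only if}\quad(\sP_k)_{\bar a,n}\ \text{ is liftable.}
\]
\end{enumerate}
\end{prop}

\begin{proof}
Since $\cO$ is complete, Lemma \ref{lem:rigid} applies to the ideal $(\varpi)$. Thus, a $G$-torsor over $\sX_m$ is determined up to isomorphism by its restriction to the residual gerbe. This restriction lifts to $(\B\mu_m)_\cO$ by \S\ref{pp:classifying}, and \ref{crit-a} follows.

In \ref{crit-b}, we replace $\sP$ by $\sP_{a,n}$ to reduce to $a=1$ and $n=1$. If $\sP(\pi)$ is unramified, then Proposition \ref{prop:compare}, applied to the pullback of $\sP$ to $\sX_m$, shows that $\sP_k$ is liftable. Conversely, suppose that $\sP_k$ is the restriction of a torsor over $(\B\bG_m)_k$. By \S\ref{pp:classifying}, there is then a liftable $\sP'$ over $(\B\mu_m)_\cO$ with $\sP'_k\simeq\sP_k$. The pullbacks of $\sP$ and $\sP'$ to $\sX_m$ are isomorphic. By \eqref{eq:constant}, we get $\sP(\pi)\simeq\sP'(\pi)\simeq\sP'(1)_F$, and the last torsor is unramified.
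\end{proof}

\begin{pp}[The building of a split group]\label{pp:building}
We keep the notation of Proposition \ref{prop:criterion} and normalize all valuations by $\mathrm{val}(\pi)=1$. We choose a finite unramified Galois extension $F_0/F$ such that $G$ has a split maximal torus $T$ over its valuation ring $\cO_{F_0}$. For a finite extension $L/F_0$, we let $\sB_L$ be the extended Bruhat--Tits building of $G_L$. We use the following standard facts, see \cite{BT72}, \cite[\S\S1--3]{Tit79}, and, for the functoriality in $L$, also \cite[\S1.3]{RTW10}.
\begin{enumerate}[label={\upshape(\arabic*)}]
\item The group $G(L)\rtimes\Aut(L/F)$ acts on $\sB_L$ by isometries. It permutes the apartments and the facets, and it acts on them by affine maps. Every finite group of isometries of $\sB_L$ has a fixed point.
\item The building is the union of the $G(L)$-translates of the apartment $X_*(T)_\bR$. The origin $o$ of this apartment is fixed by $\Aut(L/F)$, and its stabilizer in $G(L)$ is $G(\cO_L)$. For $\lambda\in X_*(T)$ and $a\in L^\times$, the element $\lambda(a)$ translates the apartment by $-\mathrm{val}(a)\lambda$.
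\item The set $G(L)\cdot X_*(T)_\bQ$ of \emph{rational points} is stable under $G(L)\rtimes\Aut(L/F)$. It meets $X_*(T)_\bR$ in $X_*(T)_\bQ$, and it meets every facet.
\item For $L\subset L'$, there is a $G(L)$-equivariant injection $\sB_L\to\sB_{L'}$ that is the identity on $X_*(T)_\bR$. It is compatible with the $F$-automorphisms of $L'$ that preserve $L$.
\end{enumerate}
\end{pp}

\begin{thm}\label{thm:tame}
Let $\cO$ be a complete discrete valuation ring with uniformizer $\pi$ and fraction field $F$, and let $G$ be a reductive $\cO$-group. If a $G$-torsor $E$ over $F$ becomes trivial over a finite tame extension, then
\[
E\simeq\sP(\pi)\quad\text{for some $m\ge1$ and some $G$-torsor $\sP$ over $(\B\mu_m)_\cO$.}
\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:criterion} \ref{crit-a}, it suffices to extend $E$ to some $\sX_m$. We choose a finite tame Galois extension $M/F$ that contains $F_0$ and trivializes $E$. The group $\Gal(M/F)$ acts by isometries on the twisted building
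\[
E(M)\times^{G(M)}\sB_M,
\]
so it fixes a point, and hence preserves a facet. By averaging the orbit of a rational point of this facet, we find a rational fixed point $b$. We write
\[
b=(\tau,\xi)\quad\text{with}\quad\tau\in E(M)\quad\text{and}\quad\xi\in X_*(T)_\bQ.
\]

Every finite tame extension of $F$ lies in $F_1(\pi^{1/e})$ for some $e$ invertible in $\cO$ and some finite unramified Galois extension $F_1/F$ that contains the $e$-th roots of unity. We choose such $e$ and $F_1\supset F_0$ for $M$. After enlarging them, we choose a power $q$ of the characteristic exponent of the residue field such that
\[
m=eq\quad\text{satisfies}\quad\lambda=-m\xi\in X_*(T).
\]
We set $L=F_1(\varpi)$ with $\varpi^m=\pi$. Then $\cO_L=\cO_{F_1}[\varpi]$ and $M\subset F_1(\varpi^q)$. Since $\lambda(\varpi)\cdot o=\xi$, the image of $b$ in $E(L)\times^{G(L)}\sB_L$ is
\[
(\tau',o),\quad\text{where}\quad\tau'=\tau\cdot\lambda(\varpi)\in E(L).
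\]
This point is fixed by $\Aut(L/F)$, because $M/F$ is Galois and $b$ is fixed by $\Gal(M/F)$.

The map $\Spec(\cO_L)\to\sX_m$ is a torsor under the finite flat $\cO$-group
\[
\Delta=\Delta'\times\mu_q,\quad\text{where}\quad\Delta'=\Gal(F_1/F)\times\mu_e.
\]
In terms of the trivialization $\tau'$, the descent datum of $E$ is the cocycle $z\in G(\Delta\times_\cO\Spec(L))$ defined by $\tau'(\delta x)=\tau'(x)\,z(\delta,x)$. We claim that $z$ extends to $\Delta\times_\cO\Spec(\cO_L)$. By flatness, the extension is then again a cocycle, so it defines the desired torsor over $\sX_m$. Since
\[
z(\delta_1\delta_2,x)=z(\delta_2,x)\,z(\delta_1,\delta_2x),
\]
it suffices to check the claim separately on $\Delta'$ and on $\mu_q$.

The scheme $\Delta'\times_\cO\Spec(\cO_L)$ is a disjoint union of copies of $\Spec(\cO_L)$, and on each copy the action is given by some $\gamma\in\Aut(L/F)$. This $\gamma$ fixes $(\tau',o)$, so $\gamma(\tau')\in\tau'\cdot G(\cO_L)$, as required. The group $\mu_q$ acts trivially on $F_1(\varpi^q)$, over which both $\tau$ and $\lambda$ are defined. Thus, on $\mu_q$ we have $z(\zeta,x)=\lambda(\zeta)$, which is integral as well.
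\end{proof}

\section{Descent along extensions of coprime degrees}

We now come to the heart of the argument. In \S\ref{sec:norm}, we prove the norm principle for torsors over $\B\mu_m$. In \S\ref{sec:local}, we combine it with \S\ref{sec:kummer} to obtain \eqref{eq:local}.

\subsection{The norm principle}\label{sec:norm}
Throughout this section, $G$ is a reductive group over a field $k$ and $\sP$ is a $G$-torsor over $(\B\mu_m)_k$. We associate to $\sP$ a subgroup of $\bZ$ that measures its ramification, and we bound this subgroup in Theorem \ref{thm:group}.

\begin{pp}[Good triples]
For a field extension $K/k$, a $c\in K^\times$, and an $n\in\bZ$, we say that the triple $(K,c,n)$ is \emph{good} if $(\sP_K)_{c,n}$ is liftable. Goodness is preserved by extensions of $K$. By \eqref{eq:constant}, if $(K,c,n)$ is good, then
\begin{equation}\label{eq:good}
\sP(cf^n)\simeq\sP(c)\quad\text{over $K'$, for every field extension $K'/K$ and every $f\in K'^{\times}$.}
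\end{equation}
\end{pp}

\begin{lem}\label{lem:good}
For $(K,c,n)$ as above and an indeterminate $s$, the following are equivalent\textup{:}
\begin{enumerate}[label={\upshape(\roman*)}]
\item\label{good-1} the triple $(K,c,n)$ is good\textup{;}
\item\label{good-2} the torsors $\sP(cs^n)$ and $\sP(c)$ are isomorphic over $K(s)$\textup{;}
\item\label{good-3} the torsor $\sP(cs^n)$ over $K\lp s\rp$ is unramified.
\end{enumerate}
In particular, if $(K,c,n)$ is good, then so are $(K,c,-n)$ and $(K,cy^n,n)$ for every $y\in K^\times$.
\end{lem}

\begin{proof}
By \eqref{eq:good}, \ref{good-1} implies \ref{good-2}, which evidently implies \ref{good-3}. By Proposition \ref{prop:criterion} \ref{crit-b} for $K[\![s]\!]$, \ref{good-3} implies \ref{good-1}. For the last assertion, we substitute $s\mapsto s^{-1}$ in \ref{good-2} and $s\mapsto ys$ in \ref{good-3}.
\end{proof}

\begin{prop}\label{prop:norm}
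Let $K/k$ be a field extension, let $c\in K^\times$, and let $K'/K$ be a finite extension of degree $d$. If $(K',c,n)$ is good, then so is $(K,c,nd)$.
\end{prop}

\begin{proof}
Every finite extension is a tower of simple ones, so we may assume that $K'=K[s]/(q)$ for a monic irreducible polynomial $q$ of degree $d$. We consider the torsor
\[
\sP(c\,q(s)^n)\quad\text{over}\quad\Spec(K[s,1/q]),
\]
and we extend it to the weighted projective line $\bP(1,m)_K$ of \S\ref{pp:weighted}.

The $q$-adic completion of $K[s]$ is a complete discrete valuation ring with uniformizer $q$ and residue field $K'$. Since $(K',c,n)$ is good, Proposition \ref{prop:criterion} \ref{crit-b} shows that our torsor is unramified there. It therefore extends to the affine line $\{u\neq0\}$.

To extend it over infinity, we write $q(s)=s^d\,\tilde q(1/s)$, so that $\tilde q$ is a polynomial with $\tilde q(0)=1$. We let $W\subset[\Spec(K[u])/\mu_m]$ be the open neighborhood of infinity on which $\tilde q(u^m)$ is invertible. We let $\sT$ be the tautological $\mu_m$-torsor over $W$, which is $[1/s]$ away from infinity. The $\mu_m$-torsor
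\[
[c\,\tilde q(u^m)^n]\cdot\sT^{-nd}\quad\text{over }W
\]
is then $[c\,q(s)^n]$ away from infinity. Thus, the pullback of $\sP$ along the resulting map $W\to\B\mu_m$ glues with our torsor over the affine line. We obtain a $G$-torsor over $\bP(1,m)_K$. Since $\tilde q(0)=1$, its restriction to the point at infinity is $(\sP_K)_{c,-nd}$.

By Proposition \ref{prop:weighted}, this $G$-torsor is a pullback from $(\B\bG_m)_K$, so its restriction to the point at infinity is liftable. Hence $(K,c,-nd)$ is good, and Lemma \ref{lem:good} removes the sign.
\end{proof}

\begin{thm}\label{thm:group}
Let $I(\sP)$ be the set of those $n\in\bZ$ for which $(K,c,n)$ is good for every field extension $K/k$ and every $c\in K^\times$.
\begin{enumerate}
\item\label{group-a} The set $I(\sP)$ is a subgroup of $\bZ$ that contains $m$.
\item\label{group-b} If $(k(t),t,n)$ is good for an indeterminate $t$, then $n\in I(\sP)$.
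\item\label{group-c} If $(k',a,e)$ is good for a finite extension $k'/k$, an $a\in k'^\times$, and an $e\ge1$, then
\[
e^2\,[k':k]\in I(\sP).
\]
\end{enumerate}
\end{thm}

\begin{proof}
For \ref{group-a}, we use Lemma \ref{lem:good}. It shows that $I(\sP)$ is stable under negation and, since $[s^m]$ is trivial, that it contains $m$. For $n,n'\in I(\sP)$, the triples $(K(s),cs^n,n')$ and $(K,c,n)$ are good, so \eqref{eq:good} gives
\[
\sP(cs^{n+n'})\simeq\sP(cs^n)\simeq\sP(c)\quad\text{over }K(s).
\]
Thus, $n+n'\in I(\sP)$.

For \ref{group-b}, we fix $K$ and $c$. The torsors $\sP(ts^n)$ and $\sP(t)$ are defined over the discrete valuation ring $K(s)[t]_{(t-c)}$. They are isomorphic over its fraction field, because the latter contains $k(t,s)$. By Proposition \ref{prop:compare}, their special fibers $\sP(cs^n)$ and $\sP(c)$ are isomorphic over $K(s)$. Hence $(K,c,n)$ is good.

For \ref{group-c}, we embed $k(t)$ into the rational function field $k'(y)$ by $t\mapsto ay^e$. This extension has degree $e\,[k':k]$. The triple $(k'(y),a,e)$ is good, so, by Lemma \ref{lem:good}, the triple $(k'(y),t,e)$ is good as well. Proposition \ref{prop:norm} then shows that $(k(t),t,e^2[k':k])$ is good, and \ref{group-b} applies.
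\end{proof}

The first consequence is a statement of Springer type that makes no reference to valuations.

\begin{cor}\label{cor:cocharacter}
Let $H$ be a reductive group over a field $k$ and let $\varphi\colon\mu_m\to H$ be a homomorphism. Let $k_1,\dots,k_r$ be finite extensions of $k$ with
\[
\gcd(m,[k_1:k],\dots,[k_r:k])=1.
\]
If $\varphi$ extends to a cocharacter of $H$ over each $k_i$, then it does so over $k$.
\end{cor}

\begin{proof}
We let $\sP$ be the trivial $H$-torsor equipped with $\varphi$. Each $(k_i,1,1)$ is good, so Theorem \ref{thm:group} shows that the group $I(\sP)$ contains $m$ and every $[k_i:k]$. Thus, it contains $1$, and $(k,1,1)$ is good.
\end{proof}

\begin{eg}
Assume that $2$ is invertible in $k$. Let $(V,h)$ be a nondegenerate Hermitian space over a central simple algebra with involution, and let $H$ be the identity component of its isometry group. The space is hyperbolic if and only if $-1$ is the value at $-1$ of a cocharacter of $H$. Indeed, the weights of such a cocharacter on $V$ are odd, so its positive and negative parts are complementary totally isotropic submodules, and the converse is evident. Corollary \ref{cor:cocharacter} thus recovers the theorem of \cite{BL90} that a space which becomes hyperbolic over an extension of odd degree is hyperbolic.
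\end{eg}

\subsection{Ramification and the degrees of splitting fields}\label{sec:local}
We are in a position to prove the local theorem \eqref{eq:local}, together with its quantitative form.

\begin{thm}\label{thm:local}
Let $\cO$ be a complete discrete valuation ring with fraction field $F$, let $G$ be a reductive $\cO$-group, and let $E$ be a $G$-torsor over $F$. Let $F_1,\dots,F_r$ be finite extensions of $F$ over which $E$ is unramified, and set
\[
n=\gcd([F_1:F],\dots,[F_r:F]).
\]
Assume either that $n$ is invertible in $\cO$ or that $E$ becomes trivial over a finite tame extension. Then $E$ is unramified over every finite extension of $F$ whose ramification index is divisible by $n^2$. In particular,
\[
\text{if }\ n=1,\quad\text{then $E$ is unramified over $F$.}
\]
\end{thm}

\begin{proof}
If $n$ is invertible in $\cO$, then so is some $[F_i:F]$, and this $F_i/F$ is tame. An unramified torsor over $F_i$ becomes trivial over an unramified extension of $F_i$, because $G$ is smooth. Thus, in both cases $E$ becomes trivial over a finite tame extension. By Theorem \ref{thm:tame}, we may write $E\simeq\sP(\pi)$ for a $G$-torsor $\sP$ over $(\B\mu_m)_\cO$. We let $k$ be the residue field of $\cO$, and we apply \S\ref{sec:norm} to $\sP_k$.

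Let $F'/F$ be a finite extension with uniformizer $\pi'$ and residue field $k'$, and write $\pi=a\pi'^{\,e}$ for a unit $a$. Proposition \ref{prop:criterion} \ref{crit-b}, applied over the valuation ring of $F'$, gives
\begin{equation}\label{eq:dictionary}
E_{F'}\ \text{ is unramified}\quad\text{if and only if}\quad(k',\bar a,e)\ \text{ is good.}
\end{equation}
Let $e_i$ and $f_i$ be the ramification index and the residue degree of $F_i/F$. By \eqref{eq:dictionary} and Theorem \ref{thm:group} \ref{group-c}, the group $I(\sP_k)$ contains $e_i^2f_i$. Hence it contains $[F_i:F]^2=e_i^2f_i^2$ for every $i$, and so it contains $n^2$. If $n^2$ divides the ramification index $e$ of $F'/F$, then $e\in I(\sP_k)$, and \eqref{eq:dictionary} shows that $E_{F'}$ is unramified.
\end{proof}

\begin{eg}
The split groups of types $G_2$, $F_4$, and $E_8$ are their own automorphism groups, so their torsors classify their forms. Thus, a group of one of these types over $F$ has good reduction as soon as it acquires good reduction over extensions of coprime degrees.
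\end{eg}

\begin{cor}\label{cor:unramified}
For any discrete valuation ring $\cO$ with fraction field $F$ and any reductive $\cO$-group $G$, every $G$-torsor over $F$ with a zero-cycle of degree one is unramified.
\end{cor}

\begin{proof}
By \S\ref{conv}, we may replace $\cO$ by its completion. Since a trivial torsor is unramified, Theorem \ref{thm:local} then applies with $n=1$.
\end{proof}

To use this corollary, we need to know that zero-cycles of degree one specialize.

\begin{lem}\label{lem:specialize}
Let $A$ be a regular local ring, let $G$ be a reductive $A$-group, and let $P$ and $P'$ be $G$-torsors over $A$.
\begin{enumerate}
\item\label{sp-a} If the generic fibers of $P$ and $P'$ are isomorphic, then so are their closed fibers.
\item\label{sp-b} If the generic fiber of $P$ has a zero-cycle of degree one, then so does its closed fiber.
\end{enumerate}
\end{lem}

\begin{proof}
For a regular parameter $x$, the residue field of the discrete valuation ring $A_{(x)}$ is the fraction field of the regular local ring $A/(x)$. By induction on the dimension, we may therefore assume that $A$ is a discrete valuation ring, and we may complete it. Part \ref{sp-a} is then contained in Proposition \ref{prop:compare}.

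In \ref{sp-b}, let $F_i$ be extensions of coprime degrees of the fraction field of $A$ that trivialize $P$. By \ref{sp-a}, applied over their valuation rings, their residue fields trivialize the closed fiber of $P$. The residue degrees divide the degrees of the $F_i$, so they are coprime as well.
\end{proof}

\section{Serre's question on zero-cycles}

It remains to pass from local to global statements. We treat rational function fields in \S\ref{sec:rational}, where the projective line suffices for this. We treat complete and semi-global fields in \S\ref{sec:semiglobal}, where we use field patching.

\subsection{Rational function fields}\label{sec:rational}
We begin with the promised statement \eqref{eq:main}.

\begin{thm}\label{thm:rational}
Let $G$ be a reductive group over a field $k$. Every $G$-torsor over $k(t_1,\dots,t_n)$ with a zero-cycle of degree one is the base change of a $G$-torsor over $k$ with a zero-cycle of degree one. In particular, if Serre's question has a positive answer for $G$ over $k$, then it has a positive answer for $G$ over $k(t_1,\dots,t_n)$.
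\end{thm}

\begin{proof}
By induction, we may assume that $n=1$. Our torsor $E$ extends to a dense open of $\bP^1_k$. By Corollary \ref{cor:unramified}, it is unramified at each of the remaining points, so it extends to $\bP^1_k$. By Proposition \ref{prop:weighted}, the restriction of this extension to $\bA^1_k$ is the base change of a $G$-torsor $E_0$ over $k$. Then $E_0$ is the fiber at the origin, so it has a zero-cycle of degree one by Lemma \ref{lem:specialize} \ref{sp-b}.
\end{proof}

\begin{cor}\label{cor:fields}
Let $k$ be algebraically closed, finite, real closed, or a number field, and let $G$ be a connected smooth affine $k$-group. Every $G$-torsor over $k(t_1,\dots,t_n)$ with a zero-cycle of degree one is trivial. In particular, a group of type $E_8$ over $k(t_1,\dots,t_n)$ that splits over finite extensions of coprime degrees is split.
\end{cor}

\begin{proof}
The field $k$ is perfect, so the unipotent radical $U$ of $G$ is defined over $k$ and is split. Over every field extension of $k$, a $G$-torsor is therefore trivial as soon as the induced $(G/U)$-torsor is. Thus, we may assume that $G$ is reductive, and by Theorem \ref{thm:rational} we may assume that $n=0$.

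Over an algebraically closed field every torsor is trivial, and the same holds over a finite field by Lang's theorem. A real closed field has no nontrivial extension of odd degree. For number fields, the positive answer to Serre's question is \cite[Corollaire 4.8]{San81}, completed for $E_8$ by the Hasse principle of \cite{Che89}. For the last assertion, we take $G$ to be split of type $E_8$, so that $G\cong\Aut(G)$.
\end{proof}

We recall that an integral $k$-variety $X$ is \emph{retract rational} if there are a dense open $U\subset X$, an open $V\subset\bA^n_k$, and $k$-morphisms $i\colon U\to V$ and $r\colon V\to U$ with $r\circ i=\mathrm{id}_U$. Stably rational varieties are examples.

\begin{thm}\label{thm:retract}
Let $G$ be a reductive group over a field $k$ and let $X$ be a retract rational $k$-variety. Every $G$-torsor $E$ over $k(X)$ with a zero-cycle of degree one is the base change of a $G$-torsor over $k$ with a zero-cycle of degree one.
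\end{thm}

\begin{proof}
We choose $U$, $V$, $i$, $r$ as above. After shrinking $U$ and replacing $V$ by its preimage, we may assume that $U$ is regular and that $E$ extends to $U$. By Lemma \ref{lem:specialize} \ref{sp-b}, every fiber of $E$ over $U$ has a zero-cycle of degree one. Hence so does the generic fiber of $r^*E$.

By Theorem \ref{thm:rational}, this generic fiber is the base change of a $G$-torsor $E_0$ over $k$ with a zero-cycle of degree one. Let $\eta$ be the generic point of $U$. By Lemma \ref{lem:specialize} \ref{sp-a}, the torsors $r^*E$ and $E_0$ are isomorphic over the residue field of $V$ at $i(\eta)$. Pulling back along $i$, we obtain $E\simeq(E_0)_{k(X)}$.
\end{proof}

Over an arbitrary field, this turns Serre's question into a problem about rationality.

\begin{cor}\label{cor:birational}
Let $G$ be a reductive group over a field $k$, let $k_1,\dots,k_r$ be finite separable extensions of coprime degrees, and set
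\[
\textstyle H=\prod_{i}\Res_{k_i/k}(G_{k_i})\quad\text{and}\quad Z=H/G.
\]
If $Z$ is retract rational, then every $G$-torsor over $k$ that becomes trivial over each $k_i$ is trivial.
\end{cor}

\begin{proof}
The counit $H_{k_i}\to G_{k_i}$ is a homomorphism that restricts to the identity on $G_{k_i}$. It therefore trivializes the $G$-torsor $H\to Z$ over $Z_{k_i}$. Thus, the generic fiber of this torsor has a zero-cycle of degree one, and by Theorem \ref{thm:retract} it descends to $k$. Since $Z$ is smooth, Lemma \ref{lem:specialize} \ref{sp-a} shows that the fibers of $H\to Z$ over the $k$-points of $Z$ are all isomorphic. The fiber over the identity coset is trivial, so they are all trivial. By the cohomology sequence and Shapiro's lemma, these fibers are exactly the torsors in the kernel of
\[
\textstyle H^1(k,G)\to H^1(k,H)\cong\prod_iH^1(k_i,G).\qedhere
\]
\end{proof}

\subsection{Complete and semi-global fields}\label{sec:semiglobal}
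Our last goal is to propagate a positive answer from a residue field to the fraction field, and then to function fields of curves over the latter.

\begin{thm}\label{thm:complete}
Let $A$ be a complete regular local ring of dimension $\le2$ and let $G$ be a reductive $A$-group. If Serre's question has a positive answer for $G$ over the residue field of $A$, then it has a positive answer for $G$ over the fraction field of $A$.
\end{thm}

\begin{proof}
Let $E$ be a $G$-torsor over the fraction field with a zero-cycle of degree one. It extends to a dense open of $\Spec(A)$, and by Corollary \ref{cor:unramified} it extends over the finitely many missing points of height $1$. By \cite[Th\'eor\`eme 6.13]{CTS79}, it then extends to $\Spec(A)$. The closed fiber of the extension has a zero-cycle of degree one by Lemma \ref{lem:specialize} \ref{sp-b}, so it is trivial. By Hensel's lemma, the extension is trivial.
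\end{proof}

\begin{thm}\label{thm:semiglobal}
Let $K_0,K_1,\dots,K_n$ be fields such that $K_0$ is algebraically closed or finite and each $K_j$ with $j\ge1$ is complete discretely valued with residue field $K_{j-1}$. Let $F$ be a finitely generated extension of $K_n$ of transcendence degree $\le1$. Serre's question has a positive answer over $F$ for every split reductive group $G$.
\end{thm}

\begin{proof}
We regard $G$ as a group over $\bZ$ and induct on $n$.

Suppose that $n=0$. If $F$ is finite or if $K_0$ is algebraically closed, then $H^1(F,G)$ is trivial by the theorems of Lang and of Steinberg, see \cite[\S8.6]{BS68}. Otherwise, $F$ is a global function field. We choose a central extension
\[
1\to\bG_m^a\to G'\to G\to1
\]
in which $G'$ is split reductive with a simply connected derived group. By Harder's theorem \cite{Har75} and Hilbert 90, the set $H^1(F,G')$ is trivial. Thus, the map $H^1(F,G)\to\mathrm{Br}(F)^a$ has a trivial kernel, and we conclude by corestriction in the Brauer group.

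Suppose that $n\ge1$. If $F/K_n$ is finite, then Theorem \ref{thm:complete} and the inductive hypothesis suffice. Otherwise, by resolution of singularities for excellent surfaces, $F$ has a regular projective model $X$ over the valuation ring of $K_n$. For a point $P$ of the closed fiber of $X$, we let $F_P$ be the fraction field of the completed local ring of $X$ at $P$. The residue field at $P$ is finitely generated of transcendence degree $\le1$ over $K_{n-1}$. By Theorem \ref{thm:complete} and the inductive hypothesis, a $G$-torsor over $F$ with a zero-cycle of degree one becomes trivial over every $F_P$.

It remains to apply the local-global principle of Harbater--Hartmann--Krashen \cite[\S\S5--6]{HHK15}. It states that, for a connected linear algebraic $F$-group that is rational as an $F$-variety, a torsor that becomes trivial over every $F_P$ is trivial. The split group $G$ is rational thanks to its open cell.
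\end{proof}

\begin{thebibliography}{dJHS11}

\bibitem[AHH21]{AHH21} J. Alper, D. Halpern-Leistner, and J. Heinloth, \emph{Cartan--Iwahori--Matsumoto decompositions for reductive groups}, Pure Appl. Math. Q. \textbf{17} (2021).

\bibitem[B\v{C}22]{BC22} A. Bouthier and K. \v{C}esnavi\v{c}ius, \emph{Torsors on loop groups and the Hitchin fibration}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022); arXiv:1908.07480.

\bibitem[Bha16]{Bha16} N. Bhaskhar, \emph{On Serre's injectivity question and norm principle}, Comment. Math. Helv. \textbf{91} (2016).

\bibitem[BL90]{BL90} E. Bayer-Fluckiger and H. W. Lenstra, Jr., \emph{Forms in odd degree extensions and self-dual normal bases}, Amer. J. Math. \textbf{112} (1990).

\bibitem[Bla11]{Bla11} J. Black, \emph{Zero cycles of degree one on principal homogeneous spaces}, J. Algebra \textbf{334} (2011).

\bibitem[BS68]{BS68} A. Borel and T. A. Springer, \emph{Rationality properties of linear algebraic groups II}, T\^ohoku Math. J. \textbf{20} (1968).

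\bibitem[BS15]{BS15} V. Balaji and C. S. Seshadri, \emph{Moduli of parahoric $\mathcal G$-torsors on a compact Riemann surface}, J. Algebraic Geom. \textbf{24} (2015).

\bibitem[BT72]{BT72} F. Bruhat and J. Tits, \emph{Groupes r\'eductifs sur un corps local I}, Publ. Math. IH\'ES \textbf{41} (1972).

\bibitem[CGP17]{CGP17} V. Chernousov, P. Gille, and A. Pianzola, \emph{A classification of torsors over Laurent polynomial rings}, Comment. Math. Helv. \textbf{92} (2017); arXiv:1510.05621.

\bibitem[Che89]{Che89} V. Chernousov, \emph{The Hasse principle for groups of type $E_8$}, Soviet Math. Dokl. \textbf{39} (1989).

\bibitem[CTS79]{CTS79} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. \textbf{244} (1979).

\bibitem[dJHS11]{dJHS11} A. J. de Jong, X. He, and J. M. Starr, \emph{Families of rationally simply connected varieties over surfaces and torsors for semisimple groups}, Publ. Math. IH\'ES \textbf{114} (2011).

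\bibitem[Flo04]{Flo04} M. Florence, \emph{Z\'ero-cycles de degr\'e un sur les espaces homog\`enes}, Int. Math. Res. Not. (2004), no.~54.

\bibitem[Gil97]{Gil97} P. Gille, \emph{La $R$-\'equivalence sur les groupes alg\'ebriques r\'eductifs d\'efinis sur un corps global}, Publ. Math. IH\'ES \textbf{86} (1997).

\bibitem[Har75]{Har75} G. Harder, \emph{\"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J. Reine Angew. Math. \textbf{274/275} (1975).

\bibitem[HHK15]{HHK15} D. Harbater, J. Hartmann, and D. Krashen, \emph{Local-global principles for torsors over arithmetic curves}, Amer. J. Math. \textbf{137} (2015).

\bibitem[MT16]{MT16} J. Martens and M. Thaddeus, \emph{Variations on a theme of Grothendieck}, Compos. Math. \textbf{152} (2016).

\bibitem[ORS26]{ORS26} D. Ofek, Z. Reichstein, and F. Scavia, \emph{Finite abelian subgroups of algebraic groups}, preprint (2026), arXiv:2608.01595.

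\bibitem[Par05]{Par05} R. Parimala, \emph{Homogeneous varieties---zero-cycles of degree one versus rational points}, Asian J. Math. \textbf{9} (2005).

\bibitem[RTW10]{RTW10} B. R\'emy, A. Thuillier, and A. Werner, \emph{Bruhat--Tits theory from Berkovich's point of view I}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{43} (2010).

\bibitem[San81]{San81} J.-J. Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. \textbf{327} (1981).

\bibitem[Ser95]{Ser95} J.-P. Serre, \emph{Cohomologie galoisienne : progr\`es et probl\`emes}, S\'eminaire Bourbaki, Expos\'e 783, Ast\'erisque \textbf{227} (1995).

\bibitem[SGA3]{SGA3} M. Demazure and A. Grothendieck, \emph{Sch\'emas en groupes II}, Lecture Notes in Math. \textbf{152}, Springer, 1970.

\bibitem[Spr52]{Spr52} T. A. Springer, \emph{Sur les formes quadratiques d'indice z\'ero}, C. R. Acad. Sci. Paris \textbf{234} (1952).

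\bibitem[Tit79]{Tit79} J. Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. \textbf{33}, Part 1 (1979).

\bibitem[Tot04]{Tot04} B. Totaro, \emph{Splitting fields for $E_8$-torsors}, Duke Math. J. \textbf{121} (2004).

\end{thebibliography}

\end{document}
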